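\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbE}{{\mathbb{E}}}
\newcommand{\bbP}{{\mathbb{P}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\ac}{{\mathrm{ac}}}
\newcommand{\pp}{{\mathrm{pp}}}
\newcommand{\veps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{t1}{Theorem 1}
\newtheorem*{t2}{Theorem 2}
\newtheorem*{t3}{Theorem 3}
\newtheorem*{t4}{Theorem 4}
\newtheorem*{t5}{Theorem 5}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
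\newtheorem*{definition}{Definition}
\newtheorem*{conjecture}{Conjecture}

\begin{document}
\title[Eigenvalue Statistics on the A.C.\ Spectrum]
{Rigidity and Bulk Universality of Eigenvalues\\
for Random Schr\"odinger Operators\\
with A.C.\ Spectrum in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive eigenvalue statistics from the spectral type for the Anderson model on $\bbZ^d$. When the potential has a
Cauchy component, we find an exact formula for the number variance. It shows that the mesoscopic level compressibility
is $0$ on the a.c.\ spectrum and $1$ on the point spectrum. For the same potentials, a.c.\ spectrum implies GOE local
statistics in boxes with a uniformly random boundary condition. For an arbitrary bounded density, it implies GOE
statistics under a random boundary condition adapted to the energy. For unitary models with random phases, the mean
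eigenvector entropy equals the mean logarithm of the discriminant per eigenvalue, which gives the Bogomolny--Giraud
relation $\chi+D_1=1$ for these models.
\end{abstract}

\maketitle

\section{Introduction} \label{s1}

Let $\Delta$ be the adjacency operator of $\bbZ^d$ and let $\{V_x\}_{x\in\bbZ^d}$ be i.i.d.\ real random variables with
a bounded density, $g$. The Anderson model and its Green's function are
\begin{equation} \label{1.1}
H=\Delta+V \qquad\quad G(z)=(H-z)^{-1}
\end{equation}
See \cite{AWbook} for background. Let $\Lambda=\{-L,\dots,L\}^d$ and $N=\abs{\Lambda}$. We write $\partial$ for the set
of sites of $\Lambda$ with a neighbor outside $\Lambda$, and $\Lambda^\circ=\Lambda\setminus\partial$. The restrictions
of $H$ and $\Delta$ to $\ell^2(\Lambda)$ are $H_\Lambda$ and $\Delta_\Lambda$.

By Fubini's theorem, for Lebesgue a.e.\ real $E$, the function $G_{00}$ almost surely has a finite, nonzero
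nontangential limit at $E$. We only consider such energies. Among them, let
\begin{align}
\Sigma_\ac &=\{E\mid \Ima G_{00}(E+i0)>0 \text{ a.s.}\} \label{1.2} \\
\Sigma_\pp &=\Bigl\{E\Bigm| \sup_{\eta>0}\,\norm{G(E+i\eta)\delta_0}<\infty \text{ a.s.}\Bigr\} \label{1.3}
\end{align}
By Jak\v{s}i\'c--Last \cite{JL}, $\Sigma_\ac$ is almost surely an essential support of the a.c.\ spectrum. By
Simon--Wolff \cite{SW}, the spectrum in an interval is almost surely pure point if and only if a.e.\ point of the
interval is in $\Sigma_\pp$. The density of states is
$\rho(E)=\lim_{\eta\downarrow0}\pi^{-1}\bbE\Ima G_{00}(E+i\eta)$. This limit exists and is positive in every case
treated below.

Our subject is how the spectral type of $H$ shows in the eigenvalues, $E_j$, of a large box. Let $\mathrm{Sine}_1$
denote the bulk limit of the GOE, normalized to have density one. The accepted picture is the following (see
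\cite{AS,AWcan}):

\begin{conjecture} For the eigenvalues of $H_\Lambda$, the point process $\{N\rho(E)(E_j-E)\}$ converges to a Poisson
process for a.e.\ $E\in\Sigma_\pp$ with $\rho(E)>0$, and to $\mathrm{Sine}_1$ for a.e.\ $E\in\Sigma_\ac$.
\end{conjecture}

Poisson statistics under exponential localization is well understood, following Molchanov \cite{Mol} and Minami
\cite{Min}; see also \cite{GK,Han}. On the a.c.\ side, the results that start from the spectral type are
one-dimensional. Avila--Last--Simon \cite{ALS} proved that for ergodic Jacobi matrices, a.c.\ spectrum forces the
eigenvalues to be locally equally spaced, with the spacing given by the density of states. Eichinger--Luki\'c--Simanek
\cite{ELS} proved equal spacing without ergodicity; see also \cite{ELY}. These arguments use $2\times2$ transfer
matrices.

In higher dimension, random matrix statistics has been obtained when the disorder or the range of the hopping is tuned
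with the size of the system \cite{VV,EK,YY}. We know of no theorem that deduces a property of the eigenvalue statistics
on $\bbZ^d$, $d\geq2$, from the presence of a.c.\ spectrum. Such a theorem must use the geometry, because on trees a.c.\
spectrum coexists with Poisson statistics \cite{AWcan}. The question has become pressing, since the preprint \cite{OAI}
proves that for each $d\geq3$ and each sufficiently small disorder, the model with uniformly distributed $V_x$ has
nontrivial, purely a.c.\ spectrum in an interval.

We prove two statements of this kind. One concerns ordinary boundary conditions and mesoscopic scales. The other
concerns random boundary conditions and the scale of individual eigenvalues. Both are cleanest for the following class.

\begin{definition} The potential has a {\it Cauchy component\/} if $V_x=Y_x+\gamma\xi_x$, where $\gamma>0$, the $\xi_x$
are independent with density $\pi^{-1}(1+\xi^2)^{-1}$, and the $Y_x$ are bounded, i.i.d., and independent of $\xi$.
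\end{definition}

The case $Y=0$ is the Lloyd model \cite{Ll}. Since $\gamma$ may be arbitrarily small, these laws are weakly dense among
all single-site laws. For them $\pi\rho(E)=\bbE\Ima(\Delta+Y-E-i\gamma)^{-1}_{00}$, so the density of states is analytic
and cannot see the spectral type. We will show that the fluctuations do see it.

Given a random Hermitian matrix with eigenvalues $E_j$, and $z=E+i\eta\in\bbC_+$, define a smoothed eigenvalue count and
the {\it level compressibility\/} by
\begin{equation} \label{1.4}
n(z)=\sum_j\frac{\eta^2}{(E_j-E)^2+\eta^2} \qquad\quad \chi(z)=\frac{2\Var n(z)}{\bbE\,n(z)}
\end{equation}
A Poisson process of constant intensity has $\chi=1$. For $\mathrm{Sine}_1$, $\chi$ tends to $0$ as the window grows.
Our first result is an identity on an arbitrary finite graph.

\begin{t1} Let $A$ be a Hermitian $N\times N$ matrix and let $\xi$ be a diagonal matrix of independent standard Cauchy
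variables. For $0\leq s\leq\gamma$, put
\begin{equation} \label{1.5}
G^s=(A+(\gamma-s)\xi-z-is)^{-1}
\end{equation}
Then the eigenvalues of $A+\gamma\xi$ obey
\begin{equation} \label{1.6}
\Var n(z)=\frac{\eta^2}{2}\int_0^\gamma\sum_x\bbE\,\frac{\abs{\partial_zG^s_{xx}}^2}{\Ima G^s_{xx}}\,ds
\end{equation}
In particular,
\begin{equation} \label{1.7}
\chi(z)\leq\veps\log\frac{e}{\veps}\leq1 \qquad\text{where}\quad
\veps=\frac{\eta\sum_x\bbE\abs{\partial_zG^0_{xx}}}{\sum_x\bbE\Ima G^0_{xx}}\in[0,1]
\end{equation}
\end{t1}

So the variance never exceeds that of a Poisson process of constant intensity with the same mean count. The deficit is
the deficit in the Schwarz--Pick inequality for the diagonal Green's function. Chalker--Lerner--Smith \cite{CLS} found
an approximate relation in this spirit by letting the potential perform a Brownian motion. With Cauchy noise, the
relation becomes exact. It identifies $\chi$ as an order parameter for the Anderson transition:

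\begin{t2} Let the potential have a Cauchy component, and let $\chi_\Lambda$ be the compressibility of $H_\Lambda$. If
$\eta_L\to0$ and $\eta_LL/\log L\to\infty$, then
\begin{equation} \label{1.8}
\lim_{L\to\infty}\chi_\Lambda(E+i\eta_L)=
\begin{cases} 0 & \text{if } E\in\Sigma_\ac \\ 1 & \text{if } E\in\Sigma_\pp \end{cases}
\end{equation}
\end{t2}

To reach the scale $1/N$, we need to know that the states near $E$ are shared among many modes, none of which stays in
the box for a time of order $N$. This holds for every bounded density.

\begin{t3} Let $E\in\Sigma_\ac$ and $\Gamma_\Lambda=1_\Lambda\Ima G(E+i/N)1_\Lambda$. Then, as $L\to\infty$,
\begin{equation} \label{1.9}
\bbE\,\abs{N^{-1}\Tr\Gamma_\Lambda-\pi\rho(E)}\to0 \qquad\quad N^{-1}\,\bbE\,\norm{\Gamma_\Lambda}\to0
\end{equation}
\end{t3}

A {\it boundary condition\/} is a real symmetric matrix, $B$, on $\ell^2(\partial)$. It defines the operator
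\begin{equation} \label{1.10}
H_{\Lambda,B}=\Delta_\Lambda+1_{\Lambda^\circ}V+B
\end{equation}
The Cayley transform maps boundary conditions onto almost all symmetric unitary matrices. The invariant probability
measure on the latter is Dyson's circular orthogonal ensemble (COE). So let $U$ be a COE matrix on $\ell^2(\partial)$,
independent of $V$, and put
\begin{equation} \label{1.11}
X=i(1+U)(1-U)^{-1}
\end{equation}
We also need the self-energy of the exterior,
\begin{equation} \label{1.12}
\Xi=1_\partial\,\Delta\,1_{\Lambda^c}(H_{\Lambda^c}-E-i/N)^{-1}1_{\Lambda^c}\,\Delta\,1_\partial
\end{equation}

\begin{t4} Let $E\in\Sigma_\ac$. Suppose that one of the following holds.
\begin{itemize}
\item[{\rm(a)}] The potential has a Cauchy component, and $B=\gamma X$.
\item[{\rm(b)}] The density $g$ is any bounded density, and
\begin{equation} \label{1.13}
B=1_\partial V-\Real\Xi+(\Ima\Xi)^{1/2}X(\Ima\Xi)^{1/2}
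\end{equation}
\end{itemize}
Then, for the eigenvalues of $H_{\Lambda,B}$, the point process $\{N\rho(E)(E_j-E)\}$ converges in distribution to
$\mathrm{Sine}_1$.
\end{t4}

\begin{remarks} 1. In both cases, $B$ is independent of the potential in $\Lambda^\circ$ and acts on a fraction $O(1/L)$
of the sites. In (a), it depends neither on $E$ nor on $V$. In (b), it describes an exterior whose outgoing waves are
sent back by a COE mirror, and it depends on $E$.

\smallskip
2. That delocalization should mean sensitivity to the boundary condition is the criterion of Edwards--Thouless
\cite{ET}. Under exponential localization the boundary is not felt; see Section~\ref{s7}.

\smallskip
3. As in \cite{ALS}, the mean spacing on the scale $1/N$ is given by the macroscopic density of states.
\end{remarks}

The theorem of \cite{OAI} quoted above makes $\Sigma_\ac$ a set of positive measure. So Theorem~4(b) gives

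\begin{corollary} \label{C1.1} Let $d\geq3$ and let $V_x$ be uniformly distributed, with sufficiently small disorder.
Then there is a set of energies of positive measure at which the eigenvalues of $H_{\Lambda,B}$, with $B$ given by
\eqref{1.13}, have GOE local statistics.
\end{corollary}

Our last theorem concerns the unitary analog of the Lloyd model, where the identities are simpler still. Let $F_0$ be
any $N\times N$ unitary matrix, let $D$ be diagonal with independent, uniformly distributed phases, and let $F=DF_0$.
The Chalker--Coddington model of the quantum Hall transition \cite{CC} has this form. Let $\lambda_j$ and $\psi_j$ be
the eigenvalues and normalized eigenvectors of $F$. The form factor and the eigenvector entropy are
\begin{equation} \label{1.14}
K(t)=\frac1N\,\bbE\abs{\Tr F^t}^2 \qquad\quad
\mathcal H=-\frac1N\sum_{j,x}\abs{\psi_j(x)}^2\log\abs{\psi_j(x)}^2
\end{equation}
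Let $w_x(r)=\Real[(1+rF)(1-rF)^{-1}]_{xx}$. This is the spectral measure of $\delta_x$, smoothed on the scale $1-r$.

\begin{t5} The eigenvalues of $F$ are almost surely simple. For $0<r<1$,
\begin{align}
\sum_{t=1}^\infty\frac{r^{2t}K(t)}{t}&=\frac1N\sum_x\bbE\,[w_x(r)\log w_x(r)] \label{1.15} \\
\bbE\,\mathcal H&=\frac1N\,\bbE\sum_{i\neq j}\log\abs{\lambda_i-\lambda_j} \label{1.16} \\
\bbE\,\mathcal H+\sum_{t=1}^\infty\frac{e^{-t/N}K(t)}{t}&=\log N+O(1) \label{1.17}
\end{align}
where the $O(1)$ is bounded by an absolute constant.
\end{t5}

At a critical point, one expects $K(t)$ to have a plateau for $1\ll t\ll N$, whose height $\chi$ is the compressibility,
and one expects $\bbE\,\mathcal H\sim D_1\log N$. Bogomolny--Giraud \cite{BG} conjectured that $\chi+D_1=1$. For the
models of Theorem~5, this is \eqref{1.17} divided by $\log N$: the logarithmic average of $K$ converges if and only if
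$\bbE\,\mathcal H/\log N$ does, and then the two limits add up to~$1$.

We stress what is not proven. We do not prove the Conjecture for $H_\Lambda$ itself. Theorem~2 stops at the scale
$\log L/L$, and Theorem~4 needs a random boundary condition. Also, like the results of \cite{ALS}, our statements about
$\Sigma_\ac$ are implications. For potentials with a Cauchy component, $\Sigma_\ac$ is expected to be nontrivial when
$d\geq3$ and the disorder is small, but \cite{OAI} treats the uniform law. Only Corollary~\ref{C1.1} depends on
\cite{OAI}.

The five theorems are proven in order in Sections~\ref{s2}--\ref{s6}. Section~\ref{s7} discusses their scope.

\section{The Variance as a Sum of Squares} \label{s2}

Here we prove Theorem~1. We first collect three standard facts \cite{AWbook}.

Let $G(z)=(A+v-z)^{-1}$ with $v$ diagonal and $\Ima v\leq0$. By the Schur complement formula,
\begin{equation} \label{2.1}
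G_{xx}(z)=\frac1{v_x-\sigma_x(z)}
\end{equation}
where $\sigma_x$ maps $\bbC_+$ into itself and does not depend on $v_x$. The ratios $G_{yx}/G_{xx}$ do not depend on
$v_x$ either. If $v_x$ is real with density $g$, and $\bbE_x$ is the average over $v_x$ alone, then
\begin{equation} \label{2.2}
\bbE_x\Ima G_{xx}\leq\pi\norm{g}_\infty
\end{equation}

Second, the Cauchy law is harmonic measure. So if $f$ is bounded and analytic in a neighborhood of the closed lower
half-plane, then for $a$ real and $p>0$,
\begin{equation} \label{2.3}
\bbE f(a+s\xi)=f(a-is) \qquad\quad \abs{f(a-is)}^p\leq\bbE\abs{f(a+s\xi)}^p
\end{equation}
Let $\xi'$ be an independent copy of $\xi$. Then $(\gamma-s)\xi+s\xi'$ has the law of $\gamma\xi$. Applying \eqref{2.3}
at each site, as Lloyd \cite{Ll} did, we get
\begin{equation} \label{2.4}
G^s=\bbE'\,(A+(\gamma-s)\xi+s\xi'-z)^{-1}
\end{equation}
where $\bbE'$ averages over $\xi'$. Hence
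\begin{equation} \label{2.5}
\bbE\,G^s_{xx}=\bbE\,G^0_{xx} \qquad\quad \bbE\abs{\partial_zG^s_{xx}}\leq\bbE\abs{\partial_zG^0_{xx}}
\end{equation}

Third, $G^s$ is a resolvent at height $\eta+s$, so the Schwarz--Pick inequality gives
\begin{equation} \label{2.6}
(\eta+s)\abs{\partial_zG^s_{xx}}\leq\Ima G^s_{xx}
\end{equation}

\begin{proof}[Proof of Theorem~1] Let $\Phi(v)=\Tr(A+v-z)^{-1}$. For $(s_x)\in[0,\gamma]^N$, put
\begin{equation} \label{2.7}
\varphi((s_x))=\bbE\abs{\Phi(v)}^2 \qquad\text{where}\quad v_x=(\gamma-s_x)\xi_x-is_x
\end{equation}
By \eqref{2.3}, $\varphi(\gamma,\dots,\gamma)=\abs{\bbE\,\Phi(\gamma\xi)}^2$ and
$\bbE[\Phi(\gamma\xi)^2]=(\bbE\,\Phi(\gamma\xi))^2$. The second identity says that the real and imaginary parts of
$\Phi(\gamma\xi)$ have the same variance. Since $n(z)=\eta\Ima\Phi(\gamma\xi)$,
\begin{equation} \label{2.8}
\Var n(z)=\frac{\eta^2}{2}\,[\varphi(0,\dots,0)-\varphi(\gamma,\dots,\gamma)]
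\end{equation}

Fix $x$ and all the variables other than $v_x$, and write $\sigma=\sigma_x(z)$. The determinant of $A+v-z$ is
$v_x-\sigma$ times a minor that does not involve $v_x$. Taking the logarithmic derivative in $z$, we get
\begin{equation} \label{2.9}
\Phi=c+\sigma'G_{xx}
\end{equation}
with $c$ independent of $v_x$. By \eqref{2.1},
\begin{equation} \label{2.10}
\partial_zG_{xx}=\sigma'G_{xx}^2 \qquad\quad \Ima G_{xx}=(s_x+\Ima\sigma)\abs{G_{xx}}^2
\end{equation}
By \eqref{2.3}, $m=\bbE_xG_{xx}=(-i\gamma-\sigma)^{-1}$ does not depend on $s_x$. Thus
\begin{equation} \label{2.11}
\bbE_x\abs{\Phi}^2=\abs{c}^2+2\Real(\bar c\,\sigma'm)+\frac{\abs{\sigma'}^2\Ima m}{s_x+\Ima\sigma}
\end{equation}
and only the last term depends on $s_x$. Using \eqref{2.10} again,
\begin{equation} \label{2.12}
-\frac{\partial}{\partial s_x}\,\bbE_x\abs{\Phi}^2=\frac{\abs{\sigma'}^2\Ima m}{(s_x+\Ima\sigma)^2}
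=\bbE_x\,\frac{\abs{\partial_zG_{xx}}^2}{\Ima G_{xx}}
\end{equation}
Since $\eta\abs{\sigma'}\leq\Ima\sigma$, the middle expression is at most $(\gamma\eta^2)^{-1}$. It is also continuous
in all the $s_y$. So $\varphi$ is $C^1$, and integrating its derivative along the diagonal $s_x\equiv s$ turns
\eqref{2.8} into \eqref{1.6}.

Now put $s=\theta\eta$ and
\begin{equation} \label{2.13}
\veps_\theta=\frac{(\eta+s)\sum_x\bbE\abs{\partial_zG^s_{xx}}}{\sum_x\bbE\Ima G^0_{xx}}
\end{equation}
By \eqref{2.5} and \eqref{2.6},
\begin{equation} \label{2.14}
\veps_\theta\leq\min(1,(1+\theta)\veps_0)
\end{equation}
Bound the integrand of \eqref{1.6} from below by the Schwarz inequality and from above by \eqref{2.6}. This gives
\begin{equation} \label{2.15}
\int_0^{\gamma/\eta}\frac{\veps_\theta^2\,d\theta}{(1+\theta)^2}\leq\chi(z)\leq
\int_0^{\gamma/\eta}\frac{\veps_\theta\,d\theta}{(1+\theta)^2}
\end{equation}
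and \eqref{1.7} follows from \eqref{2.14} and \eqref{2.15}.
\end{proof}

If $A$ is random and independent of $\xi$, the same argument gives \eqref{2.14} and \eqref{2.15} with $\Var n$ replaced
by $\bbE\Var(n\mid A)$ and all other expectations taken over $A$ as well.

\section{Compressibility and the Spectral Type} \label{s3}

This section contains the proof of Theorem~2. The a.c.\ spectrum enters the paper only through the next lemma, which
holds for any bounded density.

\begin{lemma} \label{L3.1} If $E\in\Sigma_\ac$, then $\Ima G_{00}(z)\to\Ima G_{00}(E+i0)$ in $L^1(\bbP)$ as $z\to E$
nontangentially. In particular, $\pi\rho(E)=\bbE\Ima G_{00}(E+i0)>0$.
\end{lemma}

\begin{proof} By \eqref{2.1}, $\sigma_0(z)$ almost surely converges to a point of $\bbC_+$. When it does, $G_{00}(z)$
converges uniformly in $V_0$. So $\bbE_0\abs{\Ima G_{00}(z)-\Ima G_{00}(E+i0)}\to0$ almost surely. This quantity is at
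most $2\pi\norm{g}_\infty$ by \eqref{2.2}, and bounded convergence finishes the proof.
\end{proof}

We will use the Combes--Thomas bound: for every real potential and $0<\eta\leq1$, the Green's functions of $\bbZ^d$ and
of $\Lambda$ are bounded by $C\eta^{-1}e^{-c\eta\abs{x-y}}$. In particular, finite-volume Green's functions converge
uniformly in the potential, so \eqref{2.3} and \eqref{2.4} may be used in infinite volume. We will also use the a
priori bound $\sup_{z,x,y}\bbE\abs{G_{xy}(z)}^p<\infty$ for $0<p<1$. See \cite{AM,AWbook} for both.

\begin{proof}[Proof of Theorem~2] Write $\eta=\eta_L$ and $z=E+i\eta$, and take $A=\Delta_\Lambda+Y$. By \eqref{2.3},
\begin{equation} \label{3.1}
\bbE(n\mid Y)=\eta\Ima\Tr(\Delta_\Lambda+Y-z-i\gamma)^{-1}
\end{equation}
so $\bbE\,n\sim\pi\rho(E)N\eta$. Changing one $Y_x$ changes the resolvent in \eqref{3.1} by a rank one matrix of norm at
most $2/\gamma$. By the Efron--Stein inequality, the variance of \eqref{3.1} is $O(N\eta^2)$, so it contributes
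$O(\eta)$ to $\chi_\Lambda$. By \eqref{2.15} and dominated convergence, it therefore suffices to show that, for each
fixed $\theta$, $\veps_\theta\to0$ if $E\in\Sigma_\ac$ and $\veps_\theta\to1$ if $E\in\Sigma_\pp$.

From now on, $s=\theta\eta$, $V^s=Y+(\gamma-s)\xi$, and $G^s=(\Delta+V^s-z-is)^{-1}$ acts on all of $\bbZ^d$. Consider
the sites at distance at least $C'\log L/\eta$ from $\partial$, with $C'$ large. At these sites, the Combes--Thomas
bound lets us replace the finite-volume $\partial_zG^s_{xx}$ by the infinite-volume one, with an error $o(1)$. The other
sites number $o(N)$, and each contributes at most $1/\gamma$ to the numerator of \eqref{2.13}. Thus
\begin{equation} \label{3.2}
\veps_\theta=\frac{(\eta+s)\,\bbE\abs{\partial_zG^s_{00}}}{\pi\rho(E)}+o(1)
\end{equation}

\smallskip
{\it Case 1: $E\in\Sigma_\ac$.} Apply the gradient estimate for harmonic functions to
$\zeta\mapsto\Ima G_{00}(\zeta)-\Ima G_{00}(E+i0)$. It gives
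\begin{equation} \label{3.3}
\eta\,\bbE\abs{\partial_zG_{00}(z)}\leq C\sup_{\abs{\zeta-z}=\eta/2}\bbE\abs{\Ima G_{00}(\zeta)-\Ima G_{00}(E+i0)}
\end{equation}
which tends to $0$ by Lemma~\ref{L3.1}. So $\veps_0\to0$, and $\veps_\theta\to0$ by \eqref{2.14}.

\smallskip
{\it Case 2: $E\in\Sigma_\pp$.} Realize the potential as $V=V^s+s\xi'$, so that $G^s=\bbE'G(z)$. Put $u=G^s\delta_0$ and
$\hat u=u/u_0$. Then $\Ima G^s_{00}=(\eta+s)\norm{u}^2$ and $\partial_zG^s_{00}=\sum_yu_y^2$. Hence
\begin{equation} \label{3.4}
0\leq\Ima G^s_{00}-(\eta+s)\abs{\partial_zG^s_{00}}\leq2(\eta+s)\abs{u_0}^2\sum_y(\Ima\hat u_y)^2
\end{equation}
Since $\bbE\Ima G^s_{00}\to\pi\rho(E)$, we must show that the right side has expectation $o(1)$.

Consider first the terms with $\abs{y}>\ell$. Let $q=G(z)\delta_0/G_{00}(z)$, which does not depend on $V_0$. We have
$\eta\abs{G_{y0}(z)}^2=\Ima G_{00}(z)\abs{q_y}^2/\norm{q}^2$. By Jensen's inequality and \eqref{2.2},
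\begin{equation} \label{3.5}
(\eta+s)\,\bbE\sum_{\abs{y}>\ell}\abs{u_y}^2\leq(1+\theta)\,\pi\norm{g}_\infty\,
\bbE\sum_{\abs{y}>\ell}\frac{\abs{q_y}^2}{\norm{q}^2}
\end{equation}
By \eqref{1.3} and the spectral theorem, $G(z)\delta_0$ converges in $\ell^2$ to a real vector as $\eta\downarrow0$.
Since $G_{00}(E+i0)\neq0$, $q$ converges too. So the right side of \eqref{3.5} tends to $0$ when we let $\eta\to0$ and
then $\ell\to\infty$.

Now fix $y$. The corresponding term of \eqref{3.4} is at most $2\Ima G^s_{00}\min(1,(\Ima\hat u_y)^2)$. Since $\hat u$
does not depend on $V^s_0$, \eqref{2.2} reduces us to showing that $\Ima\hat u_y\to0$ in probability. Let $\phi$ be a
bounded continuous function of finitely many values of the potential. By the inequality in \eqref{2.3},
\begin{equation} \label{3.6}
\bbE\abs{G^s_{y0}-\phi(V^s)}^{1/2}\leq\bbE\abs{G_{y0}(z)-\phi(V^s)}^{1/2}
\end{equation}
As $\eta\to0$, $\phi(V^s)-\phi(V)\to0$ in probability. By the a priori bound, we also have
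$\bbE\abs{G_{y0}(z)-G_{y0}(E+i0)}^{1/2}\to0$. Therefore
\begin{equation} \label{3.7}
\limsup_{\eta\downarrow0}\bbE\abs{G^s_{y0}-G_{y0}(E+i0)}^{1/2}\leq2\,\bbE\abs{G_{y0}(E+i0)-\phi(V)}^{1/2}
\end{equation}
and $\phi$ can be chosen to make the right side as small as we like. The same holds at $y=0$. The limits
$G_{y0}(E+i0)$ are real, and the one at $y=0$ is nonzero. So $\Ima\hat u_y\to0$ in probability.
\end{proof}

\section{No Mode Carries the Density of States} \label{s4}

We turn to Theorem~3. The idea is that $G_{0y}^2$ measures the influence of $V_y$ on $G_{00}$, and a fixed function of
independent variables depends very little on the distant ones.

\begin{lemma} \label{L4.1} $G_{0y}(E+i\eta)\to0$ in probability when $\abs{y}\to\infty$ and $\eta\downarrow0$ in any
manner.
\end{lemma}

\begin{proof} Let $\tilde G$ be the Green's function after $V_y$ is replaced by an independent copy, $\tilde V_y$. The
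random variable $G_{00}(E+i0)$ is the limit in probability of $G_{00}(E+i\eta)$. It is also a limit in probability of
functions of finitely many $V_x$. Hence $G_{00}(E+i\eta)-\tilde G_{00}(E+i\eta)\to0$ in probability in the stated limit.
By the rank one formula,
\begin{equation} \label{4.1}
G_{0y}^2=(G_{00}-\tilde G_{00})\bigl((\tilde V_y-V_y)^{-1}+G_{yy}\bigr)
\end{equation}
and the laws of the last factor are tight.
\end{proof}

\begin{proof}[Proof of Theorem~3] Let $\Gamma_{xy}=\Ima G_{xy}(E+i/N)$. By Lemma~\ref{L3.1} and stationarity,
$\Gamma_{xx}$ differs from $\Ima G_{xx}(E+i0)$ by $o(1)$ in $L^1$, uniformly in $x$. So the first claim follows from the
ergodic theorem.

Lemma~\ref{L3.1} also shows that the $\Gamma_{xx}$ are uniformly integrable. Since $\Gamma\geq0$, we have
$\abs{\Gamma_{xy}}\leq(\Gamma_{xx}\Gamma_{yy})^{1/2}$, so the $\Gamma_{xy}$ are uniformly integrable as well. By
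Lemma~\ref{L4.1},
\begin{equation} \label{4.2}
\sum_{x,y\in\Lambda}\bbE\abs{\Gamma_{xy}}=o(N^2)
\end{equation}

Fix $m>0$ and split $\Lambda$ according to whether $\Gamma_{xx}\leq m$. The norm of a positive matrix is at most the sum
of the norms of its two diagonal blocks. Bound the first block by its Hilbert--Schmidt norm and the second by its trace:
\begin{equation} \label{4.3}
\norm{\Gamma_\Lambda}\leq\biggl(m\sum_{x,y\in\Lambda}\abs{\Gamma_{xy}}\biggr)^{1/2}
+\sum_{x\in\Lambda}\Gamma_{xx}1_{\{\Gamma_{xx}>m\}}
\end{equation}
Take expectations, divide by $N$, and let $L\to\infty$ and then $m\to\infty$.
\end{proof}

\section{Reflecting the Waves at Random} \label{s5}

In this section, we prove Theorem~4. The main step is a criterion for GOE statistics in which nothing is random except
the boundary condition. It uses the secular equation $\det(S(\lambda)-U)=0$, which is familiar from quantum graphs
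\cite{KS}. The ensemble \eqref{1.11} appears in the theory of chaotic cavities \cite{Br}.

Let $A$ be real symmetric, let $W$ be a real matrix with $k$ columns, and let $X$ be given by \eqref{1.11} in dimension
$k$. Define
\begin{equation} \label{5.1}
R(z)=(A-iWW^t-z)^{-1}
\end{equation}
We consider a sequence of such data, together with numbers $\tau>0$.

\begin{proposition} \label{P5.1} Suppose that for each $t>0$, uniformly for real $\lambda$ with
$\abs{\lambda-E}\leq t/\tau$,
\begin{equation} \label{5.2}
\norm{R(\lambda)}=o(\tau) \qquad\quad \Ima\Tr R(\lambda)=(1+o(1))\,\pi\tau
\end{equation}
Then, for the eigenvalues of $A+WXW^t$, the process $\{\tau(E_j-E)\}$ converges in distribution to $\mathrm{Sine}_1$.
\end{proposition}

Recall \cite{Meh} that the COE is invariant under $U\mapsto T^tUT$ for every unitary $T$. Write its eigenvalues as
$e^{2\pi iy_j/k}$ with $\abs{y_j}<k/2$. Then $\{y_j\}$ has intensity one, and it converges to $\mathrm{Sine}_1$ as
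$k\to\infty$. The eigenvectors, $o_j$, form a Haar distributed real orthonormal basis, independent of $\{y_j\}$. Let
$Z=\sum_j\tan(\pi y_j/k)\,o_jo_j^t$, so that the COE matrix is $(1+iZ)(1-iZ)^{-1}$.

\begin{lemma} \label{L5.2} Let $M\geq0$ be nonrandom real $k\times k$ matrices with $\norm{M}\to0$ and
$\Tr M\to\pi t>0$. With probability tending to one, the number of eigenvalues of $M^{1/2}Z^{-1}M^{1/2}$ in $[1,\infty)$
equals $\#\{j\mid0<y_j\leq t\}$.
\end{lemma}

\begin{proof} The hypotheses force $k\to\infty$ and $\Tr M^2\to0$. For $i\neq j$,
\begin{equation} \label{5.3}
\bbE(o_j^tMo_j)^2=\frac{(\Tr M)^2+2\Tr M^2}{k(k+2)} \qquad\quad \bbE(o_i^tMo_j)^2\leq\frac{\Tr M^2}{k(k-1)}
\end{equation}
The first formula is the fourth moment of a uniform unit vector. The second holds because
$\sum_{i,j}(o_i^tMo_j)^2=\Tr M^2$. Also, $\bbE\,o_j^tMo_j=k^{-1}\Tr M$.

Let $c_j=\cot(\pi y_j/k)$ and fix a large $J$. Write $M^{1/2}Z^{-1}M^{1/2}=P_1+P_2$, where
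\begin{equation} \label{5.4}
P_1=\sum_{\abs{y_j}\leq J}c_j\,M^{1/2}o_jo_j^tM^{1/2}
\end{equation}
The number of terms in \eqref{5.4} has mean $2J$. By \eqref{5.3}, the Gram matrix of the vectors
$(k/\pi t)^{1/2}M^{1/2}o_j$ that occur there tends to the identity in probability. So the nonzero eigenvalues of $P_1$
are $(1+o(1))\,t/y_j$ with $\abs{y_j}\leq J$.

For the remainder, \eqref{5.3} and exchangeability of the $o_j$ give
\begin{equation} \label{5.5}
\bbE(\Tr P_2^2\mid\{y_j\})\leq\frac{3(\Tr M)^2}{k^2}\sum_{\abs{y_j}>J}c_j^2
+\frac{\Tr M^2}{k(k-1)}\biggl(\,\sum_{\abs{y_j}>J}c_j\biggr)^2
\end{equation}
Since $\abs{c_j}\leq k/(\pi\abs{y_j})$, the first term has mean at most $6t^2/J+o(1)$.

For the second term, consider $ik^{-1}\sum_j(e^{2\pi iy_j/k}+\zeta)/(e^{2\pi iy_j/k}-\zeta)$ as a function of $\zeta$.
It maps the disk to $\bbC_+$, equals $i$ at the origin, and has real boundary values. Its value at $\zeta=1$ is
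$k^{-1}\sum_jc_j$. By rotation invariance of the COE, this value is a standard Cauchy variable. The part of it with
$\abs{y_j}\leq J$ is tight. So the second term of \eqref{5.5} tends to $0$ in probability.

It follows that $\norm{P_2}\leq J^{-1/4}$ outside an event of probability $O(J^{-1/2})+o(1)$. By Weyl's inequality, the
two counts in the lemma then agree unless some $t/y_j$ is within $2J^{-1/4}$ of $1$. That has probability
$O(J^{-1/4})$, and $J$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P5.1}] For real $\lambda$ near $E$, define the scattering matrix
\begin{equation} \label{5.6}
S(\lambda)=1+2iW^tR(\lambda)W
\end{equation}
It is symmetric. From $\Ima R=R^*WW^tR=RWW^tR^*$, we see that $S$ is unitary and that $S^*W^tR=W^tR^*$. Since
$S'=2iW^tR^2W$,
\begin{equation} \label{5.7}
Q\equiv-iS^*S'=2W^tR^*RW\geq0
\end{equation}
and
\begin{equation} \label{5.8}
\Tr Q=2\Ima\Tr R \qquad\quad \norm{Q}=2\norm{\Ima R}=o(\tau)
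\end{equation}

We have $A+WXW^t-\lambda=R^{-1}+W(X+i)W^t$ and
\begin{equation} \label{5.9}
1+(X+i)W^tRW=\frac{X+i}{2i}\,(S-U)
\end{equation}
So the multiplicity of $\lambda$ as an eigenvalue of $A+WXW^t$ is $\dim\ker(S(\lambda)-U)$.

Write $S(E)=T^tT$ with $T$ unitary. Put $\tilde S=\bar TST^*$ and $\tilde U=\bar TUT^*$. Then $\tilde S(E)=1$,
$-i\tilde S^*\tilde S'=TQT^*$, and $\tilde U$ is again a COE matrix. Let $Z$ and $\{y_j\}$ be associated to $\tilde U$.
By \eqref{5.8}, $\norm{\tilde S(\lambda)-1}\to0$ uniformly for $\abs{\lambda-E}\leq t/\tau$. So we can write
$\tilde S=(1+iM)(1-iM)^{-1}$ with $M(\lambda)$ real symmetric and analytic, $M(E)=0$, and $\norm{M}\to0$.
Differentiating,
\begin{equation} \label{5.10}
M'=\tfrac12(1+iM)\,TQT^*(1-iM)\geq0
\end{equation}
Thus $\Tr M'=(1+o(1))\pi\tau$, and $M_t=M(E+t/\tau)$ satisfies the hypotheses of Lemma~\ref{L5.2}. Moreover,
\begin{equation} \label{5.11}
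\tilde S-\tilde U=2i(1-iM)^{-1}(M-Z)(1-iZ)^{-1}
\end{equation}
so the multiplicity of $\lambda$ is $\dim\ker(M(\lambda)-Z)$.

Consider a nondecreasing analytic path of symmetric matrices that starts at an invertible matrix. Its determinant has
isolated zeros, so each ordered eigenvalue vanishes at most once. Hence the sum of the dimensions of the kernels along
the path is the increase in the number of nonnegative eigenvalues, and this depends only on the endpoints. Almost surely
$Z$ is invertible. We may therefore replace the path $M(\lambda)-Z$, $E\leq\lambda\leq E+t/\tau$, by the path
$\alpha M_t-Z$, $0\leq\alpha\leq1$. Since
\[
\dim\ker(\alpha M_t-Z)=\dim\ker(\alpha M_t^{1/2}Z^{-1}M_t^{1/2}-1)
\]
the number of $E_j$ in $(E,E+t/\tau]$ is the number of eigenvalues of $M_t^{1/2}Z^{-1}M_t^{1/2}$ in $[1,\infty)$.

By Lemma~\ref{L5.2}, this number equals $\#\{j\mid0<y_j\leq t\}$ with probability tending to one. The same argument with
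$-M$ and $-Z$ handles $[E-t/\tau,E)$. The points $y_j$ do not depend on $t$, so the joint laws of the counts have the
same limits as those of $\{y_j\}$.
\end{proof}

If $A$ and $W$ are random and independent of $U$, it is enough that \eqref{5.2} hold in probability. To see this, pass
to subsequences along which it holds almost surely, and condition on $A$ and $W$. The next lemma moves the hypotheses off
the real axis.

\begin{lemma} \label{L5.3} Suppose that $N^{-1}\norm{R(E+i/N)}\to0$ in probability, and that $\bbE\Ima\Tr R(z)\leq CN$
for all $z\in\bbC_+$. Fix $\kappa$. On the half-disk $\abs{z-E}\leq\kappa/N$, $\Ima z\geq0$, both the supremum of
$N^{-1}\norm{R(z)}$ and the oscillation of $N^{-1}\Ima\Tr R(z)$ tend to $0$ in probability.
\end{lemma}

\begin{proof} The first claim follows from the Neumann series around $E+i/N$. It implies that the eigenvalues $\zeta_j$
of $A-iWW^t$, which lie in the closed lower half-plane, obey $N\min_j\abs{\zeta_j-E}\to\infty$ in probability. So,
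uniformly on each half-disk,
\begin{equation} \label{5.12}
\Ima\Tr R(z)=\sum_j\frac{\abs{\Ima\zeta_j}+\Ima z}{\abs{\zeta_j-z}^2}=(1+o(1))(a+b\Ima z)
\end{equation}
where $a=\sum_j\abs{\Ima\zeta_j}\,\abs{\zeta_j-E}^{-2}$ and $b=\sum_j\abs{\zeta_j-E}^{-2}$. Apply Markov's inequality at
$z=E+i\kappa'/N$. For all $\kappa',m>0$, it gives
\[
\limsup\,\bbP(a+b\kappa'/N>mN)\leq2C/m
\]
Hence $a/N$ is tight and $b/N^2\to0$ in probability. The second claim now follows from \eqref{5.12}.
\end{proof}

\begin{proof}[Proof of Theorem~4] In each case, we verify \eqref{5.2} with $\tau=N\rho(E)$. Let $z_0=E+i/N$.

\smallskip
(b) \ Take $A=H_\Lambda-\Real\Xi$ and $W=(\Ima\Xi)^{1/2}$. These are real because $\Xi$ is complex symmetric. Then
$A+WXW^t=H_{\Lambda,B}$ and, by the Schur complement formula, $R(z_0)=1_\Lambda G(z_0)1_\Lambda$. Since
$\Ima R(z_0)\geq N^{-1}R(z_0)R(z_0)^*$, we have $\norm{R(z_0)}^2\leq N\norm{\Gamma_\Lambda}$. This is $o(N^2)$ in
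probability by Theorem~3. The matrix $\Xi$ does not depend on the potential in $\Lambda$, so \eqref{2.2} gives the other
hypothesis of Lemma~\ref{L5.3}. That lemma and the first half of \eqref{1.9} yield \eqref{5.2}.

\smallskip
(a) \ Take $A=\Delta_\Lambda+1_{\Lambda^\circ}V$ and $W=\gamma^{1/2}1_\partial$, so that
\begin{equation} \label{5.13}
R(z)=(\Delta_\Lambda+1_{\Lambda^\circ}V-i\gamma1_\partial-z)^{-1}
\end{equation}
Let $R_1$ be the average of $1_\Lambda G(z_0)1_\Lambda$ over all $\xi_x$ with $x\notin\Lambda^\circ$. By Jensen's
inequality and Theorem~3,
\begin{equation} \label{5.14}
\bbE\norm{\Ima R_1}\leq\bbE\norm{\Gamma_\Lambda}=o(N)
\end{equation}
By \eqref{2.3}, the averaging replaces $\gamma\xi_x$ by $-i\gamma$ at these sites. The Schur complement formula then
gives $R_1^{-1}=R(z_0)^{-1}+P$, where $P=1_\partial P1_\partial$, $\Ima P\leq0$, and
$\norm{P}\leq\norm{Y}_\infty+4d^2/\gamma$. Consequently,
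\begin{equation} \label{5.15}
\norm{R_1}^2\leq N\norm{\Ima R_1} \qquad
\gamma\norm{R_11_\partial}^2\leq\norm{\Ima R_1} \qquad
\gamma\norm{1_\partial R(z_0)}^2\leq\norm{R(z_0)}
\end{equation}
Inserting these in $R(z_0)=R_1+R_1PR(z_0)$, we find
\begin{equation} \label{5.16}
\norm{R(z_0)}\leq(N\norm{\Ima R_1})^{1/2}+C\norm{\Ima R_1}^{1/2}\norm{R(z_0)}^{1/2}
\end{equation}
By \eqref{5.14}, $\norm{R(z_0)}=o(N)$ in probability.

Next, \eqref{2.3} gives
\begin{equation} \label{5.17}
\bbE(R(z)\mid Y)=(\Delta_\Lambda+1_{\Lambda^\circ}Y-z-i\gamma)^{-1}
\end{equation}
which has norm at most $1/\gamma$. So Lemma~\ref{L5.3} applies, and it only remains to identify the limit of
$N^{-1}\Ima\Tr R$.

Let $z=E+i\kappa/N$. By \eqref{5.17} and the ergodic theorem, the mean of $N^{-1}\Ima\Tr R(z)$ given $Y$ tends to
$\pi\rho(E)$ in probability. Now $R(z)$ is the average, over the $\xi_x$ with $x\in\partial$, of the resolvent of
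$\Delta_\Lambda+1_{\Lambda^\circ}Y+\gamma\xi$. Averaging decreases the variance, so the bound $\chi\leq1$ of Theorem~1
gives
\begin{equation} \label{5.18}
\Var(N^{-1}\Ima\Tr R(z)\mid Y)\leq\frac1{2\gamma\kappa}
\end{equation}
By Lemma~\ref{L5.3}, $N^{-1}\Ima\Tr R(E)$ differs from $N^{-1}\Ima\Tr R(z)$ by $o(1)$ in probability. Since $\kappa$ is
arbitrary, it converges to $\pi\rho(E)$. One more use of Lemma~\ref{L5.3} gives \eqref{5.2}.
\end{proof}

\section{Entropy and the Discriminant} \label{s6}

Finally, we prove Theorem~5. Let $\mu_x$ be the spectral measure of $\delta_x$ for $F$, and let $\bbE_x$ be the average
over the phase $D_x$.

\begin{proof}[Proof of Theorem~5] Let $\abs{\zeta}<1$. The phase $D_x$ enters only row $x$ of $1-\zeta F$. So
\begin{equation} \label{6.1}
\det(1-\zeta F)=c\,(1-D_xq_x) \qquad\quad (1-\zeta F)^{-1}_{xx}=\frac1{1-D_xq_x}
\end{equation}
where $c$ is the $xx$ minor, and neither $c$ nor $q_x=q_x(\zeta)$ depends on $D_x$. The determinant does not vanish for
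$\abs{D_x}\leq1$, so $\abs{q_x}<1$. Thus $\bbE_x(1-\zeta F)^{-1}_{xx}=1$, which is the familiar fact that
\begin{equation} \label{6.2}
\bbE_x\,\mu_x=\frac{d\theta}{2\pi}
\end{equation}

Take $\zeta=r$, and expand $\log\det(1-rF)=-\sum_tt^{-1}r^t\Tr F^t$ as a power series $\sum_\alpha c_\alpha D^\alpha$ in
the phases. The monomials are orthonormal, and $\Tr F^t$ is homogeneous of degree $t$. Hence
\begin{equation} \label{6.3}
\sum_x\sum_\alpha\alpha_x\abs{c_\alpha}^2=\sum_t\frac{r^{2t}}{t}\,\bbE\abs{\Tr F^t}^2
\end{equation}
On the other hand, by \eqref{6.1}, the coefficient of $D_x^m$ in this series is $-q_x^m/m$ for $m\geq1$. So for each $x$,
\begin{equation} \label{6.4}
\sum_\alpha\alpha_x\abs{c_\alpha}^2=\bbE\sum_{m=1}^\infty\frac{\abs{q_x}^{2m}}{m}=-\bbE\log(1-\abs{q_x}^2)
\end{equation}
By \eqref{6.1}, $w_x(r)=(1-\abs{q_x}^2)/\abs{1-D_xq_x}^2$. As a function of $D_x$, this is the Poisson kernel at
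$\bar q_x$. Therefore $\bbE_x[w_x\log w_x]=-\log(1-\abs{q_x}^2)$, and \eqref{1.15} follows.

Next we bound close pairs by the argument of Combes--Germinet--Klein \cite{CGK}. Let $n(I)$ be the number of eigenvalues
in an arc $I$ of normalized length $\abs{I}$. Let $n^x(I)$ be the same number after $D_x$ is resampled. By interlacing,
$n(I)-1\leq n^x(I)$. Since $n(I)=\sum_x\mu_x(I)$, \eqref{6.2} gives
\begin{equation} \label{6.5}
\bbE\,[n(I)(n(I)-1)]\leq\sum_x\bbE\,[\mu_x(I)\,n^x(I)]=(N\abs{I})^2
\end{equation}
So the expected number of pairs with $\abs{\lambda_i-\lambda_j}\leq\delta$ is at most $CN^2\delta$. In particular, the
eigenvalues are almost surely simple.

Let $p(\lambda)=\det(\lambda-F)$ and let $p_x$ be the $xx$ minor of $\lambda-F$. Taking residues of $p_x/p$ gives
$\abs{\psi_j(x)}^2=\abs{p_x(\lambda_j)}/\abs{p'(\lambda_j)}$. Hence
\begin{equation} \label{6.6}
N\mathcal H=\sum_j\log\abs{p'(\lambda_j)}-\sum_x\int\log\abs{p_x}\,d\mu_x
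\end{equation}
The polynomial $p_x$ does not depend on $D_x$. It is the characteristic polynomial of a contraction, so it is monic with
zeros in the closed disk. By \eqref{6.2} and Jensen's formula, each integral in \eqref{6.6} has mean zero. The first sum
is $\sum_{i\neq j}\log\abs{\lambda_i-\lambda_j}$. This proves \eqref{1.16}.

For \eqref{1.17}, take $r^2=e^{-1/N}$. Since $K(t)=1+N^{-1}\bbE\sum_{i\neq j}(\lambda_i\bar\lambda_j)^t$,
\begin{equation} \label{6.7}
\sum_t\frac{r^{2t}(1-K(t))}{t}=\frac1N\,\bbE\sum_{i\neq j}\log\abs{1-r^2\lambda_i\bar\lambda_j}
\end{equation}
Now $\abs{1-r^2\lambda_i\bar\lambda_j}^2=r^2\abs{\lambda_i-\lambda_j}^2+(1-r^2)^2$. So by \eqref{1.16}, the right side of
\eqref{6.7} exceeds $\bbE\,\mathcal H$ by
\begin{equation} \label{6.8}
(N-1)\log r+\frac1{2N}\,\bbE\sum_{i\neq j}\log\biggl(1+\frac{(1-r^2)^2}{r^2\abs{\lambda_i-\lambda_j}^2}\biggr)
\end{equation}
The first term is bounded. By the pair bound, the second is at most
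$CN\int_0^\infty\log(1+C(N\delta)^{-2})\,d\delta=O(1)$. Since $\sum_tr^{2t}/t=\log N+O(1)$, we get \eqref{1.17}.
\end{proof}

\section{Further Comments} \label{s7}

1. \ In Theorem~2, the lower bound on $\eta_L$ was needed to compare the box with $\bbZ^d$. The inequality \eqref{1.7}
itself holds on every scale. So, for the Lloyd model, sub-Poissonian variance of $H_\Lambda$ on the scale $1/N$ would
follow from $\veps\leq1-c$ on that scale. This says that eigenfunctions with neighboring eigenvalues overlap. We do not
know how to deduce it from $E\in\Sigma_\ac$ without changing the boundary condition.

\smallskip
2. \ The GOE statistics in Theorem~4 is not created by the boundary alone. Where fractional moments of the Green's
function decay exponentially, Minami \cite{Min} obtains Poisson statistics by comparing the box with smaller boxes
inside it. That comparison needs only a priori bounds for the large box, and these hold for boundary conditions
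independent of the bulk potential. In the language of Proposition~\ref{P5.1}, localized states are poles of $R$ very
close to the real axis, so \eqref{5.2} fails.

\smallskip
3. \ The case $k=1$ of \eqref{5.9} is the setting of \cite{ALS}. There $S$ is a single phase, and when that phase turns
at a locally constant speed, every boundary condition gives equally spaced eigenvalues. But a single mode then carries
the whole density of states, so the first half of \eqref{5.2} fails. Theorem~3 is what rules this out on $\bbZ^d$, and
it is the reason that $\mathrm{Sine}_1$ replaces clock spacing.

\smallskip
4. \ Theorem~1 holds on every finite graph, and Case~1 in the proof of Theorem~2 uses only local convergence. Consider
the Lloyd model on regular graphs of fixed degree at least $3$ whose girth tends to infinity. The same proof gives
$\lim_{\eta\downarrow0}\lim_{N\to\infty}\chi(E+i\eta)=0$ for $E$ in the set $\Sigma_\ac$ of the infinite tree. For small
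$\gamma$, this set has positive measure by Klein's theorem \cite{Kl}.

\smallskip
5. \ In Theorem~4(a), the Cauchy component serves two purposes. It identifies an absorbing boundary with an average of
the true exterior, which gives \eqref{5.14}, and it supplies the variance bound \eqref{5.18}. A substitute for
\eqref{5.14} under the uniform law is the main thing missing for a version of Corollary~\ref{C1.1} in which the boundary
condition does not depend on the energy.

\end{document}
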